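\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lap}{\lessapprox}
\newcommand{\core}{\mathrm{core}}
\newcommand{\lead}[1]{\smallskip\noindent\textbf{#1}\ }

\title[Blow-up on curves for 3d NLS]{Solutions to the 3d cubic nonlinear Schr\"odinger equation that blow up on an arbitrary curve, and instability of blow-up on a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing equation $i\partial_tu+\Delta u+|u|^2u=0$ on $\R^3$ without symmetry. For every nonempty compact subset $K$ of a smooth closed curve, we construct an $H^1$ solution whose singular set is exactly $K$. Its normal cross-sections follow the 2d log-log dynamics. We also prove that all the axially symmetric solutions of Holmer and Roudenko, which blow up on a circle, are unstable: their initial data are $H^1$ limits of data that blow up at a single point. Like the earlier work, the proofs use the 2d spectral property verified with numerical assistance by Fibich, Merle and Rapha\"el.
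\end{abstract}

\maketitle

\section{Introduction}

Consider the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\R^3 .
\end{equation}
It is $\dot H^{1/2}$ critical and locally well-posed in $H^1$; see \cite{Caz}. If $u$ blows up at a finite time $T$, we call $x_0$ \emph{singular} when $u(t)$ is unbounded in $H^1(B)$ as $t\nearrow T$ for every ball $B$ centered at $x_0$. This paper concerns the shape of the singular set.

On $\R^2$ the same equation is $L^2$ critical. Let $Q$ be its ground state, the positive radial decaying solution of $\Delta Q-Q+Q^3=0$. Following a 1d construction of Perelman \cite{Per}, Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5} described a stable regime in which $Q$ concentrates at the log-log scale. With the blow-up time placed at $0$, this scale obeys
\begin{equation}\label{E:law}
\lambda(t)^2=(2\pi+o(1))\,\frac{|t|}{\log|\log|t||}\,.
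\end{equation}

Singular sets of positive dimension have been obtained from this regime by imposing a symmetry that reduces the dimension. Rapha\"el \cite{R}, Rapha\"el-Szeftel \cite{RS} and Holmer-Roudenko \cite{HR2} constructed radial solutions of the quintic equation that blow up on a sphere, and Godet \cite{God} treated rotationally symmetric surfaces. For \eqref{E:NLS}, Holmer-Roudenko \cite{HR} found an open set $\mathcal P\subset H^1_{\rm axial}(\R^3)$ of data that blow up on a circle and stay in $H^{1/2}$ away from it. Zwiers \cite{Zw} obtained such a result for smoother data in all dimensions $n\ge3$. Self-similar point singularities of \eqref{E:NLS} were constructed in \cite{DF,DS}, and Fan \cite{Fan} placed 2d log-log singularities at finitely many prescribed points. We know of no singular curve for \eqref{E:NLS} obtained without symmetry. Standing rings are expected to be unstable once the symmetry is dropped; see the numerics in \cite{BFG} and the conjecture recorded in the introduction of \cite{DS}.

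Let $\cC\subset\R^3$ be a smooth compact embedded curve without boundary, possibly knotted or disconnected. For $x$ near $\cC$, let $\sigma\in\cC$ be the nearest point and $y\in\R^2$ the normal coordinate. Let $\chi(y)$ be a radial cutoff to a thin tube around $\cC$. Our main result is

\begin{theorem}\label{T:main}
Let $K\subset\cC$ be nonempty and compact, and let $\lambda,\gamma$ be the scale and phase of the planar log-log solution of N6 in \S\ref{S:not}. There exist a smooth $h\ge0$ on $\cC$ with $h^{-1}(0)=K$, a time $t_0<0$, and a solution $u\in C([t_0,0);H^1(\R^3))$ of \eqref{E:NLS} with the following behavior as $t\nearrow0$.
\begin{enumerate}
\item \emph{Singular set.} We have $\|\nabla u(t)\|_{L^2(B)}\to\infty$ for every ball $B$ centered on $K$, and $u(t)$ is bounded in $H^1$ outside every neighborhood of $K$.
\item \emph{Profile.} Set
$$u_\core(t,x)=\chi(y)\,\frac{e^{i\gamma(t-h(\sigma))}}{\lambda(t-h(\sigma))}\,Q\Big(\frac{y}{\lambda(t-h(\sigma))}\Big).$$
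Then $u-u_\core$ converges in $L^2(\R^3)$, and $\|\nabla(u-u_\core)\|_{L^2}=o(\|\nabla u_\core\|_{L^2})$.
\item \emph{Blow-up speed.} We have
$$\|\nabla u(t)\|_{L^2}^2=(1+o(1))\,\|\nabla Q\|_{L^2(\R^2)}^2\int_\cC\frac{d\sigma}{\lambda(t-h(\sigma))^2}=|t|^{-1+o(1)} .$$
Moreover $\lambda(t)^2\|\nabla u(t)\|_{L^2}^2\to|K|\,\|\nabla Q\|^2_{L^2(\R^2)}$, where $|K|$ is the length of $K$.
\item \emph{Concentration of mass.} The measures $|u(t)|^2dx$ converge weakly to the sum of $\|Q\|^2_{L^2(\R^2)}\,d\sigma|_K$ and an absolutely continuous measure.
\end{enumerate}
\end{theorem}

Thus every knot or link, every compact smooth arc, and every Cantor set on a smooth curve is a singular set. The second result shows that the stability proved in \cite{HR} fails at every point of $\mathcal P$ when non-axial perturbations are allowed. We use cylindrical coordinates $(r,\vartheta,z)$.

\begin{theorem}\label{T:inst}
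Let $u_0\in\mathcal P$, and let $K_0\subset\R/2\pi\mathbb Z$ be nonempty and compact. Every neighborhood of $u_0$ in $H^1(\R^3)$ contains a datum whose solution blows up in finite time with singular set $\{r=r_*,\ z=z_*,\ \vartheta\in K_0\}$, for some $r_*>0$ and $z_*\in\R$. In particular, $u_0$ is a limit of data that blow up at exactly one point.
\end{theorem}

Both theorems rest on the spectral property N4, whose published proof \cite{FMR} is numerically assisted. It already underlies the 2d results of Merle-Rapha\"el and \cite{HR,Zw}. We construct solutions in $H^1$ and do not prove that they are smooth. We also do not claim that every singular set lies on a curve.

Several ingredients have precedents. Delaying the blow-up time by a function vanishing on $K$ is the device used for wave equations in \cite{KV,CMZ}, and for a non-conservative Schr\"odinger equation in \cite{CHM}; there the underlying blow-up is that of an ODE. For the heat equation, a concentrating lower-dimensional solution was lifted in \cite{CMR}. Solving backward from the singular time goes back to Merle \cite{Me}. The quadratic phase and the expansion of the profile are used as in \cite{Per,RS2}, and the combination of an energy with a small multiple of a virial functional comes from \cite{RS2}. Modified energies for higher derivatives appear in \cite{RS,Zw}. The main new ingredients are the linear estimates of \S\ref{S:lin}--\ref{S:trans}.

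In \S\ref{S:not} we fix notation and state the results that we quote. The argument is outlined in \S\ref{S:out} and carried out in \S\ref{S:reg}--\ref{S:exact}. The two theorems are deduced in \S\ref{S:end}.

\section{Notation and known results}\label{S:not}

\lead{N1.} We write $f(u)=|u|^2u$ and $V[u]w=2|u|^2w+u^2\bar w$. Operators are real-linear, $(u,w)=\Re\int u\bar w$, and $\|\cdot\|$ is the $L^2$ norm. On $\R^2$, $\Lambda=1+y\cdot\nabla$. We fix a smooth $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\lead{N2.} The time remaining until blow-up is $\tau$. We write $a\lap a'$ if $a\le C_\epsilon\tau^{-\epsilon}a'$ for every $\epsilon>0$.

\lead{N3.} Let $L=1-\Delta-V[Q]$. It is invertible on real radial Schwartz functions \cite{Kw,W}. Solving order by order, we find real radial Schwartz functions $P_j$ such that $P=Q+\sum_{j=1}^{10}b^{2j}P_j$ satisfies
\begin{equation}\label{E:P}
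\Delta P-P+\tfrac{b^2}{4}|y|^2P+P^3=O(b^{22})
\end{equation}
in the Schwartz topology. In particular $LP_1=\frac14|y|^2Q$. Let $\varphi_1,\dots,\varphi_8$ be
$$Q,\quad |y|^2Q,\quad y_1Q,\quad y_2Q,\quad i\Lambda Q,\quad iP_1,\quad i\partial_1Q,\quad i\partial_2Q .$$
By Weinstein \cite{W}, $(Lw,w)\gtrsim\|w\|_{H^1}^2$ when $w$ is orthogonal to all the $\varphi_j$. Hence, for a large $C_0$, the operator $\tilde L=L+C_0\sum_j(\,\cdot\,,\varphi_j)\varphi_j$ is coercive on $H^1$.

\lead{N4.} For $w=w_1+iw_2\in H^1(\R^2)$ with $w_1,w_2$ real, put
$$H(w)=\|\nabla w\|^2+\int Q\,(y\cdot\nabla Q)\,(3w_1^2+w_2^2).$$
The \emph{spectral property} \cite{FMR} gives $H(w)\gtrsim\|\nabla w\|^2$ whenever $w_1\perp Q,\Lambda Q,yQ$ and $w_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$.

Let $X_1$ be the space of complex functions $a(|y|)\,y_1/|y|$ with norm $\|\nabla w\|$. On $X_1$ we have $\|w/|y|\|+\|w\|_{L^\infty}\lesssim\|\nabla w\|$, and the conditions involving radial functions hold automatically. Therefore
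\begin{equation}\label{E:spec}
H(w)\ge c\|\nabla w\|^2-C\sum_j(w,\varphi_j)^2,\qquad w\in X_1\cap H^1 .
\end{equation}

\lead{N5.} Put $E=e^{-ib|y|^2/4}$. The truncated profiles $\tilde Q_b$ of \cite{MR2,MR3} are radial and supported in $|y|\le2/b$, and $\bar E\tilde Q_b$ is real. They satisfy $\|e^{c|y|}(\tilde Q_b-Q)\|_{C^2}\to0$ as $b\to0$, and
$$\|\Delta\tilde Q_b-\tilde Q_b+ib\Lambda\tilde Q_b+f(\tilde Q_b)\|\le e^{-c/b}.$$
We shall work with $\hat Q_b=EP$ instead. The difference $d=\bar E\tilde Q_b-P$ is real and radial, and $Ld=\frac{b^2}4|y|^2d+o(1)d+O(b^{22})$ in $L^2$. Splitting at $|y|=b^{-1/2}$ gives $\|b^2|y|^2d\|\le b\|d\|+O(b^{22})$. Inverting $L$, we obtain
\begin{equation}\label{E:close}
\|\tilde Q_b-\hat Q_b\|_{H^1}\lesssim b^{20}.
\end{equation}

\lead{N6.} We use two \emph{model solutions}, translated so as to blow up at $t=0$. For them $\tau=-t$.

The \emph{planar} solution $u_\flat$ solves the 2d cubic equation with datum $(1+\alpha)Q$, for a small $\alpha>0$. It is radial and Schwartz, with negative energy. By \cite{MR1,MR2,MR3,MR4,MR5}, on some interval $[t_*,0)$ there are $C^1$ parameters $\lambda,b>0$ and $\gamma$ such that, with $ds/dt=\lambda^{-2}$, $\xi=0$ and $u=u_\flat$,
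\begin{equation}\label{E:rates}
b\sim1/\log|\log\tau|,\qquad\lambda^2\sim b\tau,
\end{equation}
\begin{equation}\label{E:mod}
\Big|\frac{\lambda_s}\lambda+b\Big|+|b_s|+|\gamma_s-1|+\frac{|\xi_s|}\lambda+\lambda\Big\|\nabla\Big(u-\frac{e^{i\gamma}}\lambda\tilde Q_b\Big(\frac{y-\xi}\lambda\Big)\Big)\Big\|\le e^{-c/b}.
\end{equation}
For the pointwise form of \eqref{E:mod}, see also \cite{PR} and \cite[\S2.2]{CR}. Moreover \eqref{E:law} holds, and $u_\flat-\lambda^{-1}e^{i\gamma}Q(y/\lambda)$ converges in $L^2$.

The \emph{axial} solution $u_\circ$ solves \eqref{E:NLS} with any datum in $\mathcal P\cap H^\infty$. It blows up on a circle $\{r=r_*,z=z_*\}$ with $r_*$ close to $1$, and we put $y=(r-r_*,z-z_*)$. By \cite[Theorem 1.1, BSO 3 and Step 6]{HR}, it satisfies \eqref{E:rates} and \eqref{E:mod}, with $\xi(t)\to0$ and the norm taken in $L^2(\R^3)$. The exterior Strichartz bound of \cite[Step 16, part C]{HR} and Sobolev embedding give
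\begin{equation}\label{E:L5}
u_\circ\in L^5\big([t_*,0)\times\{r<\tfrac14\}\big).
\end{equation}

In both cases $|\xi|\lap\tau^{1/2}$ and $s(t)-s(t_*)\lesssim|\log\tau|\log|\log\tau|$. On a \emph{unit interval}, meaning one of length $1$ in $s$, each of $\lambda,\tau,b$ varies by a bounded factor. We move $t_*$ closer to $0$ when convenient.

\lead{N7.} The \emph{cross-section} $U(t,y)$, $y\in\R^2$, is either $u_\flat$ or $\zeta(4|y|)u_\circ$. We set
$$U=\frac{e^{i\gamma}}\lambda\,v\Big(s,\frac{y-\xi}\lambda\Big),\qquad U_c=\frac{e^{i\gamma}}\lambda\,\hat Q_b\Big(\frac{y-\xi}\lambda\Big),\qquad\cL=i\partial_t+\Delta_y+V[U].$$

\section{Outline}\label{S:out}

The solution will be close to $U(t-h(\sigma),y)$ near $\cC$. The obstacle is the transverse instability of a line of solitons. A perturbation with frequency $k$ along the curve can grow exponentially in $s$ when $\lambda|k|\sim1$, and a loss of $e^{Cs}$ exceeds every power of $1/\tau$. However, each frequency stays in the dangerous range only for a rescaled time $O((\log|\log\tau|)^2)$, so its total loss is $\tau^{-o(1)}$. The proof is arranged so that losses of this size do no harm.

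\lead{Step 1.} Derivatives of the model solutions obey the bounds suggested by scaling (\S\ref{S:reg}).

\lead{Step 2.} The flow linearized at $Q$ has conserved forms equivalent to the $L^2$ norm and, on $X_1$, to the $\dot H^1$ norm (\S\ref{S:forms}).

\lead{Step 3.} Solutions of $\cL w=0$ split into components that behave like $\lambda^j$, $|j|\le2$. This lets us invert $\cL$ (\S\ref{S:lin}).

\lead{Step 4.} The backward flow of $\cL-k^2$ grows at most like $\tau^{-1-o(1)}$, uniformly in $k$ (\S\ref{S:trans}).

\lead{Step 5.} Three corrections give an approximate solution whose error is a positive power of $|t|$ (\S\ref{S:app}).

\lead{Step 6.} We remove this error by solving backward from $t=0$. Step 4 is applied on balls in which $\cC$ is almost straight (\S\ref{S:exact}).

\section{Step 1. Regularity of the model solutions}\label{S:reg}

Let $u$ be $u_\circ$ or $u_\flat$. For $u_\circ$ put $\Omega=\{r>\frac18\}$ and $\Omega_0=\{r<\frac14\}$. For $u_\flat$ put $\Omega=\R^2$ and $\Omega_0=\emptyset$. We give the proofs for $u_\circ$; for $u_\flat$, omit the terms on $\Omega_0$.

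\begin{lemma}\label{L:Hj}
We have $\|u\|_{H^j}\lap\tau^{-j/2}$ for every $j$. The function $m=1+\lambda^{5/3}\|u\|_{W^{1,6}(\Omega)}$ satisfies
\begin{equation}\label{E:m}
\int_s^{s+1}m\lesssim1,\qquad\lambda\|u-U_c\|_{L^\infty(\Omega)}\lesssim b^5m^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The functions below have a bounded number of Fourier modes in $\vartheta$. On the $n$th mode, conjugation by $\sqrt r$ turns $e^{it\Delta}$ into an operator on $L^2(dr\,dz)$ whose kernel has modulus $c|t|^{-3/2}\sqrt{rr'}\,|J_n(rr'/2t)|\lesssim|t|^{-1}$. So the planar Strichartz estimates hold on $\Omega$. Combining them with the 3d estimates by the Christ-Kiselev lemma \cite{CK}, we get, for any $t_I$ in an interval $I$,
\begin{align*}
\|w\|_{S(I)}&:=\|w\|_{L^\infty_IL^2}+\|w\|_{L^3_IL^6(\Omega)}+\|w\|_{L^{10/3}(I\times\Omega_0)}\\
&\lesssim\|w(t_I)\|+\|(i\partial_t+\Delta)w\|_{L^1_IL^2+L^{10/7}_{I,x}} .
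\end{align*}
The planar Gagliardo-Nirenberg inequality for $\sqrt r\,w$ gives $\|w\|_{L^6(\Omega)}\lesssim\|w\|^{1/3}\|w\|_{H^1}^{2/3}$. Hence $\|u\|_{L^6(\Omega)}\lesssim\lambda^{-2/3}$. We also have the product estimates
\begin{align*}
\|f(u)\|_{H^j(\Omega)}&\lesssim\|u\|^2_{L^6(\Omega)}\|u\|_{W^{j,6}(\Omega)},\\
\|f(u)\|_{W^{j,10/7}(\Omega_0)}&\lesssim\|u\|_{L^5(\Omega_0)}^2\|u\|_{W^{j,10/3}(\Omega_0)} .
\end{align*}
A unit interval $I$ splits into boundedly many pieces on which $\|u\|_{L^3L^6(\Omega)}$ and $\|u\|_{L^5L^5(\Omega_0)}$ are small. Therefore
\begin{equation}\label{E:pers}
\|\partial^\alpha u\|_{S(I)}\lesssim\|u(t_I)\|_{H^j},\qquad|\alpha|\le j .
\end{equation}
The case $j=1$ gives the first bound in \eqref{E:m}. The second follows from \eqref{E:close}, \eqref{E:mod} and the planar inequality $\|q\|_{L^\infty}\lesssim\|q\|^{2/9}\|q\|_{H^1}^{4/9}\|q\|_{W^{1,6}}^{1/3}$.

The Sobolev bound is known for $j\le1$. Assume it up to some $j\ge1$. Take a partition $\omega_0(r)+\omega_1(r)=1$ subordinate to $\Omega_0,\Omega$. For $|\alpha|=j$, the function $w=\partial^\alpha u$ solves $iw_t+\Delta w+\omega_1V[u]w+G=0$, where
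$$G=G_0+G_1,\qquad G_0=\omega_0\partial^\alpha f(u),\qquad G_1=\omega_1(\partial^\alpha f(u)-V[u]w).$$
The energy $\mathcal E_\alpha=\|\nabla w\|^2-(\omega_1V[u]w,w)$ satisfies
$$\partial_t\mathcal E_\alpha=2(\nabla w,i\nabla G)-2(\omega_1V[u]w,iG)-(\omega_1(\partial_tV[u])w,w).$$
Integrate over a unit interval $I$. Put $Y=\|u(t_I)\|_{H^{j+1}}$ and $k_I=\|u\|_{L^5(I\times\Omega_0)}$, and use \eqref{E:pers}.
\begin{itemize}
\item The term with $\nabla G_0$ is $\lesssim k_I^2Y^2$.
\item $\nabla G_1$ is a sum of products of three derivatives of $u$, each of order at most $j$, with total order at most $j+1$. Placing each in $L^3L^6(\Omega)$, the contribution is $\lap\tau^{-(j+1)/2}Y$.
\item The terms of degree six in $u$ are $\lesssim\lambda^{-8/3}|I|^{1/3}\|u\|^2_{L^3W^{j,6}(\Omega)}\lap\tau^{-j-1}$.
\item There remains $\iint\omega_1|u||\Delta u||w|^2$. Place $\Delta u$ in $L^\infty L^2$ if $j=1$, and one factor $w$ if $j\ge2$. Place the other factors in $L^3L^6$. The result is $\lap\tau^{-(j+1)/2}Y+\tau^{-j-1}$.
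\end{itemize}
At a fixed time, $|(\omega_1V[u]w,w)|\lesssim\lambda^{-4/3}\|w\|^{4/3}\|w\|_{H^1}^{2/3}$. So, for a suitable $C_\epsilon$,
$$e:=\Big(\sum_\alpha\mathcal E_\alpha+C_\epsilon\tau^{-j-1-2\epsilon}\Big)^{1/2}\sim\|u\|_{H^{j+1}}+\tau^{-(j+1)/2-\epsilon}.$$
Across consecutive unit intervals we obtain $e_{n+1}\le(1+Ck_n^2)e_n+C\tau_n^{-(j+1)/2-\epsilon}$. By \eqref{E:L5}, $\sum k_n^5<\infty$, so $\prod_{l\le n}(1+Ck_l^2)\le\exp(Cn^{3/5})$. Since $n\lesssim|\log\tau|\log|\log\tau|$, both this product and $n$ are $\lap1$. This completes the induction.
\end{proof}

Since $\int b\,ds\sim|\log\tau|$ and $b\to0$, \eqref{E:m} implies, for each fixed $C$,
\begin{equation}\label{E:gron}
\exp\Big(C\int_{s(t_*)}^sb^2m\Big)\lap1 .
\end{equation}
From the lemma and the equation we also get
\begin{gather}
\|\partial_t^i\partial_y^\alpha U\|\lap\tau^{-i-|\alpha|/2},\label{E:Utame}\\
\|\nabla(v-\hat Q_b)\|\lesssim b^{20},\qquad\|v-\hat Q_b\|_{L^\infty}\lesssim b^5m^{1/2}.\label{E:v}
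\end{gather}

\begin{lemma}\label{L:out}
Let $\varrho=\min(1,|y|)$. Then $\|\varrho\nabla u\|+\|\varrho u\|_{L^\infty}\lap1$. Away from any neighborhood of $\{y=0\}$, $u$ is bounded in every $H^j$, and so is smooth up to $t=0$.
\end{lemma}

\begin{proof}
Let $p$ be a real smooth axial function with bounded derivatives and $|p|\lesssim\varrho$. Then $w=p\,\partial u$ solves $iw_t+\Delta w+V[u]w=[\Delta,p]\partial u$. The right side has $L^2$ norm $\lap\tau^{-1}$, whose time integral is $\lap1$. If $p$ is supported in $\Omega_0$, then \eqref{E:L5} and the Strichartz estimates give $\|w\|\lap1$. If $p$ is supported in $\Omega$, then
$$\|V[u]w\|\lesssim\lambda^{-2}b^2m\|w\|+\|pU_c^2\|_{L^\infty}\|\nabla u\|,$$
and the last term is $\lap\tau^{-1}$. Gronwall's inequality and \eqref{E:gron} again give $\|w\|\lap1$. Hence $\|\varrho\nabla u\|\lap1$.

Interpolating with Lemma \ref{L:Hj} at an arbitrarily high order gives $\|pu\|_{H^j}\lap\tau^{-(j-1)/2}$ for $j\ge1$. Thus $|pu|\lap\tau^{-1/4}$ everywhere, and $|pu|\lap1$ on $\Omega$ by the planar Sobolev inequality.

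Let $\phi,\tilde\phi$ be cutoffs vanishing near $\{y=0\}$, with $\tilde\phi=1$ on the support of $\phi$. Then
$$\partial_t\|\phi u\|_{H^j}\lesssim\|\tilde\phi u\|_{H^{j+1}}+\|\tilde\phi u\|^2_{L^\infty}\|\tilde\phi u\|_{H^j}.$$
By induction on $n\ge1$, we get $\|\phi u\|_{H^j}\lap1+\tau^{(n-j)/2}$ for all $\phi$ and all $j\ge1$. For $n\ge j$ the right side of the differential inequality is integrable, so $\phi u$ is bounded in $H^j$.
\end{proof}

\section{Step 2. Two conserved quadratic forms}\label{S:forms}

\begin{lemma}\label{L:F}
There is a symmetric operator $\mathcal K$ on $L^2(\R^2)$ such that $\langle y\rangle^n\nabla^j\mathcal K\langle y\rangle^n$ is bounded for all $n$ and $j=0,1$, and such that
$$\mathcal F(w)=\|w\|^2+(\mathcal Kw,w)$$
is equivalent to $\|w\|^2$ and is conserved by $w_s=-i\tilde Lw$.
\end{lemma}

\begin{proof}
Write $\tilde L=1-\Delta-\tilde V$, so that $\langle y\rangle^n\tilde V\langle y\rangle^n$ is bounded for all $n$. For $\mu\in\R$ we have $((\mu+i\tilde L)w,iw)=(\tilde Lw,w)\gtrsim\|w\|^2$. By the Fredholm alternative, and a Neumann series for large $|\mu|$, the resolvent $R_\mu=(\mu+i\tilde L)^{-1}$ exists and has norm $\lesssim\langle\mu\rangle^{-1}$. Define
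$$\mathcal F(w)=\frac1\pi\int_\R(w,iR_\mu w)\,d\mu=\frac1\pi\int_\R(\tilde LR_\mu w,R_\mu w)\,d\mu .$$
The last integrand is positive for $w\ne0$. It is conserved, because the flow commutes with $R_\mu$ and preserves $(\tilde L\,\cdot,\cdot)$.

With the free resolvent $R^0_\mu=(\mu+i(1-\Delta))^{-1}$ in place of $R_\mu$, the first integral equals $\|w\|^2$. So $\mathcal K$ is the symmetric part of $\frac i\pi\int(R_\mu-R^0_\mu)\,d\mu$. Now
$$R_\mu-R^0_\mu=R^0_\mu\,i\tilde V\,R^0_\mu+R_\mu^0\,i\tilde V\,R_\mu\,i\tilde V\,R_\mu^0 .$$
On each polynomially weighted $L^2$ space, $\nabla^jR_\mu^0$ has norm $\lesssim\langle\mu\rangle^{-1+j/2}$ for $j=0,1$. This gives the stated bounds for the integral and for its adjoint. In particular $\mathcal K$ is compact, so the positive form $\mathcal F$ is coercive.
\end{proof}

For $w=w_1+iw_2\in X_1$ and large $R$, put $\zeta_R=\zeta(\log|y|/\log R)$ and
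$$\|w\|_*=\|\langle y\rangle^{-2}w\|+\|\langle y\rangle^{-2}\nabla w\|,\qquad\mathcal M_R(w)=(\zeta_Rw_1,\Lambda(\zeta_Rw_2)).$$
Then $\|w\|_*\lesssim\|\nabla w\|$ and $|\mathcal M_R(w)|\le C_R\|\nabla w\|^2$. We claim that if $\eta_s=-iL\eta+G$ in $X_1$, then
\begin{equation}\label{E:vir}
\partial_s\mathcal M_R(\eta)\ge c\|\eta\|_*^2-\frac{C}{\log R}\|\nabla\eta\|^2-C\sum_j(\eta,\varphi_j)^2-C_R\|\zeta_RG\|\,\|\nabla\eta\| .
\end{equation}
Indeed, along $w_s=-iLw$ one has $\partial_s(w_1,\Lambda w_2)=H(w)$. Apply this identity and \eqref{E:spec} to $w=\zeta_R\eta$. The commutator contributes at most
$$C\int|[\Delta,\zeta_R]\eta|\,|\Lambda w|\lesssim\frac1{\log R}\int\Big(|\nabla\eta|+\frac{|\eta|}{|y|}\Big)^2 ,$$
and $\|(1-\zeta_R)\eta\|_*\lesssim R^{-1}\|\nabla\eta\|$. This proves \eqref{E:vir}.

Next define
$$\mathcal G(w)=(\tilde Lw,w)-\mathcal F(w)=\|\nabla w\|^2-((\tilde V+\mathcal K)w,w).$$
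The last term is a compact form on $X_1$ and is $O(\|w\|_*^2)$.

\begin{lemma}\label{L:G}
For $w\in X_1$ we have $\mathcal G(w)\ge c\|\nabla w\|^2-C\sum_j(w,\varphi_j)^2$.
\end{lemma}

\begin{proof}
It suffices to prove coercivity on $X_1^\perp=\{w\in X_1:w\perp\varphi_j\text{ for all }j\}$. The equation $\eta_s=-iL\eta$ defines a group on $X_1$, as a bounded perturbation of the free group. It preserves $X_1^\perp$, because $L\partial_1Q=0$ and $L(iy_1Q)=-2i\partial_1Q$. On that subspace $L=\tilde L$, so $\mathcal G$ is conserved. For an orbit bounded in $X_1^\perp$, averaging \eqref{E:vir} in time and then letting $R\to\infty$ gives
\begin{equation}\label{E:dec}
\liminf_{s\to\infty}\|\eta(s)\|_*=0 .
\end{equation}
Orbits in $X_1^\perp\cap H^1$ are bounded in $H^1$, since $(\tilde L\eta,\eta)$ is conserved. For them \eqref{E:dec} gives $\mathcal G\ge0$. By density, $\mathcal G\ge0$ on $X_1^\perp$.

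By compactness, it remains to show that the null space of $\mathcal G$ in $X_1^\perp$ is trivial. This space is finite-dimensional and invariant. If it is nontrivial, it contains an orbit $e^{as}\eta_0(s)$ with $a\in\R$ and $\eta_0\neq0$ periodic. The case $a=0$ contradicts \eqref{E:dec}. If $a\ne0$, write Duhamel's formula for the free group from the end at which the orbit decays. Since $V[Q]$ maps $X_1$ into $H^1$, the orbit lies in $H^1$. It is then bounded, a contradiction.
\end{proof}

\section{Step 3. The linearized equation in the cross-section}\label{S:lin}

Consider Schwartz solutions of $(\cL-k^2)w=F$, where $k\in\R$. Writing $w=\lambda^{-1}e^{i\gamma}\varepsilon(s,(y-\xi)/\lambda)$, we get
\begin{equation}\label{E:eps}
\varepsilon_s=\mathcal A_b\varepsilon+\mathcal D\varepsilon+B\varepsilon+G,
\end{equation}
where
\begin{gather*}
\mathcal A_b=i(\Delta-1+V[\hat Q_b])-b\Lambda,\qquad\mathcal D=\Big(\frac{\lambda_s}\lambda+b\Big)\Lambda+\frac{\xi_s}\lambda\cdot\nabla,\\
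B=i(V[v]-V[\hat Q_b])-i(\gamma_s-1+\lambda^2k^2).
\end{gather*}
The source satisfies $\|G\|\,ds=\|F\|\,dt$ and $\|\nabla G\|\,ds=\lambda\|\nabla F\|\,dt$.

We work in $X=L^2$ or, when $U=u_\flat$, in $X=X_1$. Assume $\lambda|k|\le b^3$. Then \eqref{E:v} gives $\|B\|_{X\to X}\lesssim b^5m$. For $X_1$ this uses $\|\varepsilon\|_{L^\infty}\lesssim\|\nabla\varepsilon\|$.

\subsection{The finite-dimensional part}
A computation gives $\bar E\mathcal A_bE=-iL_b$, where $L_b=1-\Delta-\frac{b^2}4|y|^2-V[P]$. Let $\dot P=\partial P/\partial(b^2)$. By \eqref{E:P}, up to Schwartz errors $O(b^{20})$,
\begin{align*}
L_b(iP)&=0,& L_b(iy_jP)&=-2i\partial_jP,& L_b(i|y|^2P)&=-4i\Lambda P,\\
L_b\dot P&=\tfrac14|y|^2P,& L_b\partial_jP&=\tfrac{b^2}2y_jP,& L_b\Lambda P&=b^2|y|^2P-2P .
\end{align*}
For $j=1,2$, define
\begin{gather*}
Z_1=iEP,\qquad Z_2=bE\Lambda P,\qquad Z_3=ib^2E|y|^2P,\qquad Z_4=b^3E\dot P,\\
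Z_{4+j}=E\partial_jP,\qquad Z_{6+j}=ibEy_jP .
\end{gather*}
Up to $O(b^{19})$, the operator $b^{-1}\mathcal A_b$ acts by
\begin{gather*}
Z_1\mapsto0,\qquad Z_2\mapsto2Z_1-Z_3,\qquad Z_3\mapsto-4Z_2,\qquad Z_4\mapsto-\tfrac14Z_3,\\
Z_{4+j}\mapsto-\tfrac12Z_{6+j},\qquad Z_{6+j}\mapsto-2Z_{4+j}.
\end{gather*}
This is a constant matrix $M$, with characteristic polynomial $x^2(x^2-4)(x^2-1)^2$. On $X_1$ only $Z_5$ and $Z_7$ occur, with eigenvalues $\pm1$.

After removal of the powers of $b$, the functions $i\bar EZ_j$ agree with the $\varphi_j$ up to order, sign and $O(b^2)$. The matrix $(\varphi_j,i\varphi_l)$ is invertible, because
\begin{gather*}
(Q,\Lambda Q)=0,\qquad(Q,P_1)=\tfrac18\|yQ\|^2,\\
(|y|^2Q,\Lambda Q)=-\|yQ\|^2,\qquad(y_jQ,\partial_jQ)=-\tfrac12\|Q\|^2 .
\end{gather*}
So there is a unique decomposition $\varepsilon=\sum c_jZ_j+\eta$ with $(\eta,iZ_j)=0$ for all $j$, and
$$b^3|c|+\|\eta\|_X\lesssim\|\varepsilon\|_X\lesssim|c|+\|\eta\|_X .$$
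The operators $i\mathcal A_b$ and $i\mathcal D$ are symmetric. Differentiating the orthogonality conditions and using \eqref{E:mod}, we find $(\eta_s-\mathcal A_b\eta-\mathcal D\eta,iZ_j)=O(b^{20}\|\eta\|_X)$. Projecting \eqref{E:eps} therefore gives
\begin{equation}\label{E:sys}
|c_s-bMc|+\|\eta_s-\mathcal A_b\eta-\mathcal D\eta\|_X\lesssim\mathsf e:=b^2m\,(|c|+\|\eta\|_X)+b^{-3}\|G\|_X .
\end{equation}

\subsection{The dichotomy}
Give the \emph{exponent} $j$ to the component of $c$ in the generalized eigenspace of $M$ for the eigenvalue $-j$. Give $\eta$ the exponent $0$ if $X=L^2$, and $1$ if $X=X_1$. For a real $\theta$, let $x_+$ and $x_-$ be the sums of the norms of the components with exponent above and below $\theta$, respectively.

\begin{proposition}\label{P:dich}
Let $\theta\notin\{0,\pm1,\pm2\}$ if $X=L^2$, and $|\theta|<1$ if $X=X_1$. There is $s_\theta$ such that, if $s_\theta\le s_1\le s_2$ and $\lambda|k|\le b^3$ on $[s_1,s_2]$, then
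$$\sup_{[s_1,s_2]}\lambda^{-\theta}(x_++x_-)\lesssim_\theta(\lambda^{-\theta}x_+)(s_1)+(\lambda^{-\theta}x_-)(s_2)+\int_{s_1}^{s_2}\lambda^{-\theta}b^{-3}\|G\|_X\,ds .$$
\end{proposition}

\begin{proof}
Let $X=L^2$. The function $\tilde\eta=\bar E\eta$ satisfies $(\tilde\eta,\varphi_j)=O(b^2\|\eta\|)$, and $V[P]-V[Q]=O(b^2)$. So \eqref{E:sys} becomes
$$\tilde\eta_s=-i\tilde L\tilde\eta+\tilde{\mathcal D}\tilde\eta+O_{L^2}(\mathsf e).$$
Here $\tilde{\mathcal D}$ is a real combination of $i|y|^2$, $iy_j$, $\Lambda$ and $\partial_j$, with coefficients $O(b^2)$. These operators are skew, and their products with $\mathcal K$ are bounded. Lemma \ref{L:F} gives
\begin{equation}\label{E:Fs}
|\partial_s\mathcal F(\tilde\eta)|\lesssim\mathsf e\,\|\eta\| .
\end{equation}

Let $X=X_1$. Since $\hat Q_b-Q=O(b)$ and $(\eta,\varphi_j)=O(b\|\eta\|_*)$, we now have
$$\eta_s=-i\tilde L\eta+\frac{\lambda_s}\lambda\Lambda\eta+O_{X_1}(b\|\eta\|_*+\mathsf e).$$
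The first term conserves $\mathcal G$, and $(\nabla\Lambda\eta,\nabla\eta)=\|\nabla\eta\|^2$. Hence
$$\partial_s\mathcal G(\eta)\le-2b\,\mathcal G(\eta)+Cb\|\eta\|_*\|\nabla\eta\|+C\mathsf e\|\nabla\eta\| .$$
Given $\epsilon>0$, bound the middle term by $\epsilon b\|\nabla\eta\|^2+C_\epsilon b\|\eta\|_*^2$. Put $\mathcal H=\mathcal G(\eta)-C_1b\,\mathcal M_R(\eta)$. Choose $C_1$ so that the first term of \eqref{E:vir} absorbs $C_\epsilon b\|\eta\|_*^2$, and then $R$ so that $C_1/\log R\le\epsilon$. In \eqref{E:vir} the source has $\|\zeta_RG\|\le C_R(b\|\nabla\eta\|+\mathsf e)$. For large $s$, Lemma \ref{L:G} gives $\mathcal H\sim\|\nabla\eta\|^2$ with constants independent of $\epsilon$, and we obtain
\begin{equation}\label{E:Hs}
\partial_s\mathcal H\le-(2-C\epsilon)\,b\,\mathcal H+C_\epsilon\,\mathsf e\,\|\nabla\eta\| .
\end{equation}

Measure $\eta$ by $\mathcal F(\tilde\eta)^{1/2}$ or $\mathcal H^{1/2}$, and $c$ by norms adapted to the Jordan form of $M$. Let $S$ be the supremum in the statement. By \eqref{E:sys}, \eqref{E:Fs} and \eqref{E:Hs}, for some $\epsilon'>0$,
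$$\pm\partial_s(\lambda^{-\theta}x_\pm)\le-\epsilon'b\,\lambda^{-\theta}x_\pm+Cb^2mS+C\lambda^{-\theta}b^{-3}\|G\|_X .$$
Integrate the first inequality forward from $s_1$ and the second backward from $s_2$. By \eqref{E:m},
$$\int_{s_1}^{s_2}\exp\Big(-\epsilon'\Big|\int_{s'}^sb\,\Big|\Big)\,b^2m\,ds'\lesssim\frac1{\epsilon'}\sup_{s'\ge s_\theta}b .$$
So the terms containing $S$ are absorbed if $s_\theta$ is large.
\end{proof}

We fix $t_*$ so that $s(t_*)$ can serve as $s_\theta$ for $\theta=\frac32$ in $L^2$ and for $\theta=0$ in $X_1$. For other $\theta$, the compact interval $[s(t_*),s_\theta]$ is covered by Gronwall's inequality. Taking $\theta$ just below $-2$, we see that solutions of $\cL w=F$ satisfy
\begin{equation}\label{E:fwd}
\|w(t)\|\lap\tau^{-1}\Big(\|w(t_*)\|+\int_{t_*}^t|t'|\,\|F(t')\|\,dt'\Big).
\end{equation}

\subsection{Two right inverses}
The first will remove the curvature term.

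\begin{lemma}\label{L:W}
Let $U=u_\flat$. There is $W=a(t,|y|)\,y/|y|$ with Schwartz components such that $\cL W_j=\partial_jU$ for $j=1,2$, and
$$\|\nabla W\|+\|W\|_{L^\infty}\lap1,\qquad\|\partial_tW\|\lap\tau^{-1/2},\qquad\|\partial_t^i\partial_y^\alpha W\|\lap\tau^{-i-|\alpha|/2}.$$
Moreover, $W$ is bounded in $H^1$ away from $y=0$.
\end{lemma}

\begin{proof}
Work in $X_1$ with $F=\partial_1U$, and let $t_n\nearrow0$. Take data at $t_*$ on the line spanned by the mode of exponent $-1$, chosen so that $x_-(t_n)=0$. This is one linear equation in one unknown. It is solvable because, by Proposition \ref{P:dich} with $\theta=0$, the homogeneous problem has only the zero solution.

By \eqref{E:Utame}, the source integral $\int\lambda^{1-\theta}b^{-3}\|\nabla F\|\,dt$ is finite for every $\theta<1$. So the data are bounded. Applying the proposition again on $[s_\theta,s(t_n)]$ gives $\|\nabla\varepsilon\|\lesssim_\theta\lambda^\theta$, uniformly in $n$. Along a subsequence the data converge, and we obtain a Schwartz solution $W_1$ with $\|\nabla W_1\|\lap1$. Rotation gives $W_2$, and N4 gives the $L^\infty$ bound.

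Differentiating the equation and using \eqref{E:fwd} and \eqref{E:Utame}, we get $\|\nabla^jW\|\lap\tau^{-1-j/2}$ by induction on $j\ge0$. Interpolation with the bound on $\nabla W$ improves this to $\tau^{-(j-1)/2}$ for $j\ge1$. The equation now gives $\|\partial_tW\|\lap\tau^{-1/2}$, so $W$ converges in $L^2$. The remaining derivative bounds follow from the equation. Finally, if $\phi$ vanishes near $0$, Lemma \ref{L:out} gives $\partial_t\|\phi W\|_{H^1}\lesssim\|W\|_{H^2}+1\lap\tau^{-1/2}$, which is integrable.
\end{proof}

\begin{lemma}\label{L:S}
Consider smooth Schwartz-valued $F$ with $\|F\|\lap1$ and $\|\nabla F\|\lap\tau^{-1/2}$. There is a linear map $\mathcal S$ on such $F$ with $\cL\mathcal SF=F$ and
$$\|\mathcal SF\|\lap\tau,\qquad\|\nabla\mathcal SF\|\lap\tau^{1/2},\qquad\|\mathcal SF(t)\|\lesssim\int_{t_*}^0\lambda^{-3/2}b^{-3}\|F\|\,dt' .$$
If $U=u_\flat$, then $\mathcal S$ commutes with rotations.
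\end{lemma}

\begin{proof}
For $1<\theta<2$, $x_+$ consists of the single mode of exponent $2$. Let $w_n$ solve $\cL w_n=F$ with $x_-(t_n)=0$ and $x_+(t_*)=0$. As above, this is one linear equation in one unknown, uniquely solvable by Proposition \ref{P:dich} with $\theta=\frac32$. The same application gives the third bound. Taking $\theta$ close to $2$ gives $\|w_n\|\lap\tau$ on $[t_*,t_n]$, uniformly in $n$.

Next, $\cL\partial w_n=\partial F-(\partial V[U])w_n$ has norm $\lap\tau^{-1/2}$. At $t_n$, the function $w_n$ is a multiple of one rescaled mode, so $\|\nabla w_n(t_n)\|\lap|t_n|^{1/2}$. Apply the proposition to $\partial w_n$ with $\theta$ just below $1$. Its finite-dimensional component $x_+(s_\theta)$ is bounded by $C_\theta\|w_n\|$, after an integration by parts. This gives $\|\nabla w_n\|\lap\tau^{1/2}$.

For $n'>n$, the proposition with $\theta=\frac32$ bounds $w_n-w_{n'}$ on $[t_*,t_n]$ by $C|t_n|^{1/5}$. Put $\mathcal SF=\lim w_n$. When $U=u_\flat$, the conditions defining $w_n$ are invariant under rotations.
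\end{proof}

\section{Step 4. Frequencies along the curve}\label{S:trans}

\begin{proposition}\label{P:trans}
For every $\epsilon>0$ there is $C_\epsilon$, independent of $k\in\R$, such that solutions of $(\cL-k^2)w=0$ satisfy
\begin{equation}\label{E:trans}
\|w(t)\|\le C_\epsilon\,|t|\,|t'|^{-1-\epsilon}\,\|w(t')\|,\qquad t_*\le t\le t'<0 .
\end{equation}
The same bound holds in $L^2(\R^3)$ for $(\cL+\partial_z^2)w=0$.
\end{proposition}

\begin{proof}
By \eqref{E:mod}, $\lambda b$ and $\lambda b^{-3}$ are decreasing. So $[t,t']$ splits into at most three intervals, on which respectively $\lambda|k|\ge b^{-1}$, $b^3\le\lambda|k|\le b^{-1}$, and $\lambda|k|\le b^3$.

On the first interval, put $H_k=k^2-\Delta$ and $N=\int_0^\infty e^{-\mu H_k}\,\bar U_c^2\,e^{-\mu H_k}\,d\mu$. Then
$$H_kN+NH_k=\bar U_c^2,\qquad\|N\|+\lambda^2\|\partial_tN\|\lesssim(\lambda k)^{-2}\le b^2 .$$
Since $w_t=-iH_kw+iV[U]w$, we have
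\begin{gather*}
\partial_t\|w\|^2=2\Re\Big(-i\int\bar U^2w^2\Big),\\
\partial_t\int w\,Nw=-i\int\bar U_c^2w^2+O(\lambda^{-2}b^2m\|w\|^2).
\end{gather*}
By \eqref{E:v}, the quantity $I=\|w\|^2-2\Re\int w\,Nw\sim\|w\|^2$ satisfies $|I_s|\lesssim b^2mI$. By \eqref{E:gron}, the growth on this interval is at most $C_\epsilon|t'|^{-\epsilon}$.

Let $\ell=\log|\log|t'||$, so that $b\gtrsim1/\ell$ on $[t,t']$. On the second interval, $\lambda$ changes by a factor $O(\ell^4)$. Since $\lambda_s/\lambda\sim-b$, its length in $s$ is $O(\ell^2)$. There we use only $|\partial_s\|w\||\lesssim m\|w\|$. The growth is at most $e^{C\ell^2}\le C_\epsilon|t'|^{-\epsilon}$.

On the third interval, apply Proposition \ref{P:dich} with $\theta$ just above $2$, so that $x_+=0$. The backward growth is at most $C\ell^3(\lambda(t)/\lambda(t'))^\theta$. Multiplying the three factors and using \eqref{E:rates} proves \eqref{E:trans}.

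For the last statement, expand in $z$ with the real kernel $\cos kz+\sin kz$. This transform is unitary up to a constant, commutes with $V[U]$, and turns $\partial_z^2$ into $-k^2$.
\end{proof}

\section{Step 5. The approximate solution}\label{S:app}

We treat two cases together. In \emph{Case I}, $\cC$ is arbitrary and $U=u_\flat$. In \emph{Case II}, $\cC$ is the singular circle of $u_\circ$, and $U$ is the cross-section of $u_\circ$.

Use arclength $\sigma$ and a local oriented parallel frame of the normal bundle. If $\kappa(\sigma)\in\R^2$ is the curvature vector in this frame and $g=1-\kappa\cdot y$, then
$$dx=g\,dy\,d\sigma,\qquad\Delta=\Delta_y-g^{-1}\kappa\cdot\nabla_y+g^{-1}\partial_\sigma\,g^{-1}\partial_\sigma$$
in a tube $|y|<4\delta\le\frac14$. Two such frames differ by a constant rotation. In Case I all our operations commute with rotations, so the functions below are globally defined. In Case II we use the global coordinates $y$ of N6. Take radial cutoffs $\chi=\zeta(|y|/\delta)$ and $\chi_1$, with $\chi_1=1$ for $|y|\le2\delta$ and $\chi_1=0$ for $|y|\ge3\delta$.

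Choose a smooth $h_0\ge0$ on $\cC$ vanishing exactly on $K$, and put $h=\frac12|t_*|e^{-1/h_0}$. For all $j$ and $\epsilon>0$,
\begin{equation}\label{E:h}
|\partial_\sigma^jh|\le C_{j,\epsilon}\,h^{1-\epsilon}.
\end{equation}
Fix $\nu=\frac1{10}$, and write $U_h=U(t-h(\sigma),y)$.

\begin{proposition}\label{P:app}
There is $u_a\in C^\infty([t_*/2,0);H^\infty(\R^3))$ with the following properties. Here $F=i\partial_tu_a+\Delta u_a+f(u_a)$, and $\lap$ refers to $\tau=|t|$.
\begin{enumerate}
\item $\|u_a-\chi U_h\|_{L^\infty}\lap1$ and $\|\partial_tu_a\|_{L^\infty}\lap|t|^{-3/2}$.
\item $\|F\|\lap|t|^{\nu/2}$ and $\|\nabla F\|\lap|t|^{-1/2-\nu/2}$.
\item $u_a-\chi U_h$ converges in $L^2$, and $\|\nabla(u_a-\chi U_h)\|\lap1$. Outside every neighborhood of $K$, $u_a$ is bounded in $H^1$.
\item In Case II, replace $h$ by $h/n$. Then \textup{(1)} and \textup{(2)} hold uniformly in $n$. Moreover $u_a\to u_\circ$ and $F\to0$ in $H^1$ as $n\to\infty$, locally uniformly in $t<0$.
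\end{enumerate}
\end{proposition}

\subsection{A class of functions}
In the proof we use the variables $(\tau,\sigma,y)$, where $\tau=h(\sigma)-t$, and $\lap$ refers to this $\tau$. We let $\tau$ range over all of $(0,|t_*|]$; the physical region $t<0$ is $\tau>h$. The functions $U,W$ and the operator $\cL$ are evaluated at time $-\tau$. Put
\begin{gather*}
D=\partial_\sigma+h'\zeta(h/\tau)\,\partial_\tau,\qquad\mathcal B=-g^{-1}\kappa\cdot\nabla_y+g^{-1}Dg^{-1}D,\\
\mathcal N(u)=-i\partial_\tau u+\Delta_yu+\mathcal Bu+f(u).
\end{gather*}
In the physical region, $D$ is the $\sigma$-derivative at fixed $t$, and $\mathcal N(u)$ is the left side of \eqref{E:NLS}.

For $\beta\in\{0,\nu\}$, say that $w\in\cT_\beta^\mu$ if, for all $i,j,\alpha$,
$$\sup_\sigma\|\partial_\tau^i\partial_\sigma^j\partial_y^\alpha w\|_{L^2_y}\lap\tau^{\mu-(1+2\beta)(i+|\alpha|/2)} .$$
Such $w$ satisfy $|w|\lap\tau^{\mu-1/2-\beta}$. The union $\cT_\beta=\bigcup_\mu\cT^\mu_\beta$ is an algebra, closed under differentiation. By \eqref{E:h}, $D$ maps $\cT^\mu_\beta$ to $\cT_\beta^{\mu-2\beta}$. Interpolating, one variable at a time, against derivatives of arbitrarily high order gives
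\begin{equation}\label{E:interp}
w\in\cT_\beta\ \text{ and }\ \sup_\sigma\|w\|_{L^2_y}\lap\tau^\mu\quad\Longrightarrow\quad w\in\cT_\beta^\mu .
\end{equation}
In $\tau$, the interpolation is done on intervals of length comparable to $\tau^{1+2\beta}$. We have $U,W\in\cT_0^0$.

\subsection{First approximation}
In Case I, put $w_1=\kappa\cdot W$ and $u_1=\chi(U+w_1)$. Since $\cL w_1=\kappa\cdot\nabla U$, the error $F_1=\mathcal N(u_1)$ is
\begin{align*}
F_1={}&\chi(1-g^{-1})\,\kappa\cdot\nabla U-g^{-1}(\kappa\cdot\nabla\chi)U-g^{-1}\kappa\cdot\nabla(\chi w_1)+g^{-1}Dg^{-1}Du_1\\
&+[\Delta_y,\chi](U+w_1)+(\chi^3-\chi)f(U+w_1)\\
&+\chi\big(f(U+w_1)-f(U)-V[U]w_1\big).
\end{align*}
By Lemmas \ref{L:out} and \ref{L:W}, each term is $\lap1$ in $L^2_y$. For the first, note that $|1-g^{-1}|\lesssim|y|$. The last is $O(|U||w_1|^2+|w_1|^3)$.

In Case II, put $u_1=\chi U+(1-\chi)u_\circ(t,x)$. By Lemma \ref{L:out}, we can extend $u_\circ$ smoothly to $t>0$ on $\{|y|\ge\delta/2\}$. Then $u_1$ is defined in the tube for all $\tau$. Put
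$$F_1=\chi g^{-2}D^2U+[\Delta,\chi](U-u_\circ)+f(u_1)-\chi f(U)-(1-\chi)f(u_\circ).$$
This equals $\mathcal N(u_1)$ in the physical region. The sum of the terms after the first is supported in $\delta\le|y|\le2\delta$, where everything is smooth and bounded.

In both cases \eqref{E:interp} gives $F_1\in\cT_0^0$. Also $F_1$ is supported in $|y|\le2\delta$, and $|u_1-U|\lap1$ in the tube.

\subsection{Second approximation}
Let $\tilde w=-\mathcal SF_1$ for each $\sigma$. By Lemma \ref{L:S}, $\mathcal S$ commutes with $\partial_\sigma$, and
$$\|\partial_\sigma^j\tilde w\|\lap\tau,\qquad\|\nabla_y\partial_\sigma^j\tilde w\|\lap\tau^{1/2}.$$
Since $\tilde w$ may have limited regularity, we truncate it. Put $\Theta=\zeta(\tau^{1/2+\nu}|\nabla_y|)$ and $w_2=\chi_1\Theta\tilde w$.

We check that $w_2\in\cT^1_\nu$. By \eqref{E:Utame}, multiplication by $\partial_\tau^lV[U]$ has norm $\lap\tau^{-1-l}$ on each Sobolev space defined by powers of $1-\tau\Delta_y$. The equation for $\tilde w$ then gives, by induction on $i$,
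$$\|(1-\tau\Delta_y)^{-i}\partial_\tau^i\partial_\sigma^j\tilde w\|\lap\tau^{1-i}.$$
The claim follows from the frequency support of $\Theta$. Next,
$$F_1+\cL\Theta\tilde w=(1-\Theta)F_1+[V[U],\Theta]\tilde w-i(\partial_\tau\Theta)\tilde w .$$
The $L^2_y$ norm of the right side is at most
$$C\tau^{1/2+\nu}\big(\|\nabla F_1\|+\|\nabla V[U]\|_{L^\infty}\|\tilde w\|+\tau^{-1}\|\nabla\tilde w\|\big)\lap\tau^\nu .$$
Put $u_2=u_1+w_2$ and $F_2=F_1+\mathcal N(u_2)-\mathcal N(u_1)$. This is the error of $u_2$ in the physical region, and
\begin{align*}
F_2={}&\chi_1(F_1+\cL\Theta\tilde w)+[\Delta_y,\chi_1]\Theta\tilde w+\mathcal Bw_2\\
&+\big(f(u_2)-f(u_1)-V[U]w_2\big).
\end{align*}
The last three terms are $\lap\tau^{1/2}$ in $L^2_y$. Indeed $\|\nabla_y\Theta\tilde w\|\lap\tau^{1/2}$ and $D^2w_2\in\cT_\nu^{1-4\nu}$, while $|U|\lap\tau^{-1/2}$ and $|u_1-U|+|w_2|\lap1$. By \eqref{E:interp}, $F_2\in\cT_\nu^\nu$.

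\subsection{Third approximation}
Where $h>0$, the error $F_2$ need not vanish at $t=0$. We now restrict to the physical region and use the variables $(t,x)$, recalling that $|t|\le\tau$. Put
$$\psi=1-\zeta(\tau^2/|t|),\qquad w_3=it\psi F_2,\qquad u_a=u_2+w_3 .$$
Then
$$F=(1-\psi-t\partial_t\psi)F_2+\big(-t\psi\,\partial_tF_2+\Delta w_3+f(u_2+w_3)-f(u_2)\big).$$
We have $|t\partial_t\psi|\lesssim1$, and by \eqref{E:h} the $\sigma$-derivatives of $\psi$ are $\lap1$. The first term is supported where $\tau^2\le2|t|$, so its $L^2_y$ norm is $\lap|t|^{\nu/2}$. The second is supported where $\tau^2\ge|t|$, and its norm is $\lap|t|\tau^{-1-\nu}\le|t|^{(1-\nu)/2}$. A spatial derivative costs at most $\tau^{-1/2-\nu}\le|t|^{-1/2-\nu}$. Integrating in $\sigma$ proves (2).

Property (1) follows from $U,W\in\cT_0^0$, $|W|\lap1$, $w_2\in\cT^1_\nu$ and $F_2\in\cT^\nu_\nu$, with Lemma \ref{L:out} in Case II.

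For (3), note that $w_2$ is bounded in $H^1(\R^3)$ and $w_3\to0$ in $H^1(\R^3)$. In each cross-section, $w_2$ and $W$ are continuous in $L^2_y$ up to $\tau=0$, so they converge in $L^2(\R^3)$ by dominated convergence. Also $|h'|\,\|\partial_tW\|\lap\tau^{1/2}$. Outside a neighborhood of $K$, either $h$ or $|y|$ is bounded below. So (3) follows from Lemmas \ref{L:out} and \ref{L:W}.

For (4), the constants above depend on $h$ only through \eqref{E:h}, which holds uniformly for $h/n$. The formula for $F_1$ in Case II shows that $F_1\to0$ with all derivatives, locally uniformly in $\tau>0$. By the third bound of Lemma \ref{L:S} and dominated convergence, $\tilde w\to0$ in $L^2_y$, uniformly in $\tau$ and $\sigma$. Interpolating with the uniform bounds, we find that $w_2$, $F_2$ and $w_3$ tend to $0$ with all derivatives, locally uniformly in $t<0$. This proves (4) and Proposition \ref{P:app}.\qed

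\section{Step 6. The exact solution}\label{S:exact}

In this section $\lap$ refers to $\tau=|t|$.

\begin{proposition}\label{P:exact}
There is $t_1<0$, depending only on $U$, $\cC$ and the constants in \eqref{E:h} and Proposition \ref{P:app}\textup{(1)}, with the following property. Let $t_1\le t_0<0$ and $0<A\le1$, and suppose that on $[t_0,0)$
\begin{equation}\label{E:Fsmall}
\|F\|\le A|t|^{\nu/3},\qquad\|\nabla F\|\le A|t|^{-1/2-2\nu/3}.
\end{equation}
Then \eqref{E:NLS} has a solution $u=u_a+w\in C([t_0,0);H^1)$ with
\begin{equation}\label{E:boot}
\|w\|\le A|t|^{1+\nu/4},\qquad\|\nabla w\|\le A|t|^{1/2-\nu}.
\end{equation}
\end{proposition}

\begin{proof}
Let $t_n\nearrow0$, and solve \eqref{E:NLS} backward from $u(t_n)=u_a(t_n)$. The solution is smooth as long as it is bounded in $H^1$. Assume that \eqref{E:boot} holds on $[t,t_n]$, where $t\ge t_0$. We improve both bounds at time $t$ by a factor $\frac12$.

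The equation for $w$ is
$$iw_t+\Delta w+V[u_a]w=-F-N(w),\qquad N(w)=f(u_a+w)-f(u_a)-V[u_a]w .$$
We have $|u_a|\lap|t|^{-1/2}$. By \eqref{E:boot} and the 3d Gagliardo-Nirenberg inequalities,
\begin{gather*}
\|N(w)\|_{L^1}\lap A^2|t|^{3/2},\qquad\|N(w)\|\lap A^2|t|^{3/5},\\
\|f(u_a+w)-f(u_a)\|\lap A .
\end{gather*}

\emph{The gradient.} Put
$$\mathcal E=\tfrac12\|\nabla w\|^2-\int\Big(\tfrac14|u_a+w|^4-\tfrac14|u_a|^4-\Re(f(u_a)\bar w)\Big).$$
The integral is $\lap A^2|t|$ in absolute value, and $\mathcal E(t_n)=0$. Moreover
$$\partial_t\mathcal E=(\nabla w,i\nabla F)-(f(u_a+w)-f(u_a),iF)-(N(w),\partial_tu_a),$$
so $|\partial_t\mathcal E|\lap A^2|t|^{-5\nu/3}$. Hence $\|\nabla w(t)\|\lap A|t|^{1/2-5\nu/6}$.

\emph{The $L^2$ norm.} Put $t'=\min(t_n,-|t|^{1+\nu})$ and $\rho=|t|^{1/3}$. Take a partition of unity $\sum\beta_j^2=1$ on $\R^3$, with $|\nabla^l\beta_j|\lesssim\rho^{-l}$, subordinate to balls $B_j$ of radius $\rho$ with bounded overlap.

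If $\operatorname{dist}(B_j,\cC)\ge\rho$, put $U_j=0$. Otherwise choose $\sigma_j\in\cC$ within $\rho$ of $B_j$. Let $(\bar y,\bar z)$ be the Cartesian coordinates given by the normal frame and the tangent at $\sigma_j$, and put $U_j(t'',x)=U(t''-h(\sigma_j),\bar y)$. On such a ball, $y=\bar y+O(\rho^2)$ and $|\sigma-\sigma_j|\lesssim\rho$. By \eqref{E:Utame} and \eqref{E:h},
$$|\nabla_yU_h|\lap|t''|^{-1},\qquad|\partial_\sigma U_h|\lap|t''|^{-1/2}$$
at time $t''$. On the other balls, $|u_a|\lap\rho^{-1}$ by Lemma \ref{L:out}. So, for all $j$ and all $t''\in[t,t']$,
$$\|u_a-U_j\|_{L^\infty(B_j)}\lap\rho^2|t''|^{-1}+\rho|t''|^{-1/2}+\rho^{-1}\lesssim|t|^{-1/3-\nu}.$$
The function $\beta_jw$ solves $(i\partial_t+\Delta+V[U_j])\beta_jw=G_j$, where
$$G_j=[\Delta,\beta_j]w+(V[U_j]-V[u_a])\beta_jw-\beta_j(F+N(w)).$$
On $[t,t']$ we therefore have
\begin{align*}
\Big(\sum_j\|G_j\|^2\Big)^{1/2}&\lap\frac{\|\nabla w\|}\rho+\frac{\|w\|}{\rho^2}+|t|^{-1/3-\nu}|t''|^{-1/2}\|w\|+\|F\|+\|N(w)\|\\
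&\lap A\big(|t|^{1/6-\nu}+|t|^{\nu/3}\big)\lesssim A|t|^{\nu/3}.
\end{align*}
Proposition \ref{P:trans} applies to each potential $V[U_j]$, since the delay $h(\sigma_j)\ge0$ only decreases the right side of \eqref{E:trans}. Apply Duhamel's formula and sum in $\ell^2_j$:
$$\|w(t)\|\lap\frac{|t|}{|t'|}\|w(t')\|+A|t|^{\nu/3}\int_t^{t'}\frac{|t|}{|t''|}\,dt'' .$$
Either $w(t')=0$ or $|t'|=|t|^{1+\nu}$. In both cases \eqref{E:boot} gives
$$\|w(t)\|\lap A\big(|t|^{1+\nu/4+\nu^2/4}+|t|^{1+\nu/3}\big).$$

Both estimates gain a positive power of $|t|$ over \eqref{E:boot}. So, if $|t_1|$ is small, the solution exists on $[t_0,t_n]$ and satisfies \eqref{E:boot} there. These solutions are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$ on compact subintervals of $[t_0,0)$. A subsequence converges, weakly in $H^1$ at each time and locally in $L^4$, to a solution of \eqref{E:NLS} that satisfies \eqref{E:boot}. By uniqueness in $L^\infty H^1$ \cite[Chapter 4]{Caz}, the limit is continuous with values in $H^1$.
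\end{proof}

\section{The singular set, the blow-up speed, and instability}\label{S:end}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take Case I. By Proposition \ref{P:app}(2), \eqref{E:Fsmall} holds with $A=1$ when $|t_0|$ is small. Let $u$ be given by Proposition \ref{P:exact}. By \eqref{E:boot} and Proposition \ref{P:app}(3), $u$ is bounded in $H^1$ away from $K$, the difference $u-\chi U_h$ converges in $L^2$, and
\begin{equation}\label{E:rest}
\|\nabla(u-\chi U_h)\|\lap1 .
\end{equation}

By \eqref{E:h}, $h$ vanishes to infinite order on $K$. So the set $\{h\le|t|\}$ has length at least $c_\epsilon|t|^\epsilon$ in any neighborhood of a point of $K$. On that set, \eqref{E:mod} shows that $\nabla_yU_h$ has $L^2_y$ norm $\gtrsim|t|^{-1/2}$ on any fixed disc about $y=0$, for small $|t|$. With \eqref{E:rest}, this proves (1). It also shows that
$$J(t):=\int_\cC\lambda(t-h(\sigma))^{-2}\,d\sigma=|t|^{-1+o(1)} .$$

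The convergence in (2) follows from N6 and dominated convergence in $\sigma$. By \eqref{E:h}, the $\sigma$-derivatives of $\chi U_h$ and $u_\core$ are $\lap1$ in $L^2$. By N5 and \eqref{E:mod}, $\nabla_y(\chi U_h-u_\core)$ is $o(\lambda(t-h)^{-1})$ in $L^2_y$ as $h-t\to0$, and it is bounded when $h-t$ is bounded below. Since $g=1+O(|y|)$, we get
$$\|\nabla(u-u_\core)\|^2=o(J),\qquad\|\nabla u_\core\|^2=(\|\nabla Q\|^2+o(1))\,J .$$
As $\lambda$ is decreasing, $\lambda(t)^2J(t)\to|K|$ by dominated convergence. This proves (2) and (3).

Finally, the part of $u_\core$ with $\sigma\notin K$ converges strongly in $L^2$. The part with $\sigma\in K$ converges weakly to $0$, and its squared modulus converges to $\|Q\|^2d\sigma|_K$. Together with (2), this proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inst}]
Since $\mathcal P$ is open in $H^1_{\rm axial}$, we may assume that $u_0\in H^\infty$. Let $u_\circ$ be its solution, translated to blow up at time $0$. Take Case II, with $K$ the part of the singular circle where $\vartheta\in K_0$, and with $h/n$ in place of $h$.

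By Proposition \ref{P:app}(4), the time $t_1$ of Proposition \ref{P:exact} is independent of $n$. Put $t_0=t_1$. The powers in Proposition \ref{P:app}(2) are strictly better than those in \eqref{E:Fsmall}, and $F\to0$ in $H^1$ locally uniformly. So \eqref{E:Fsmall} holds on $[t_0,0)$ with constants $A_n\to0$. For large $n$ we obtain solutions $u_n$ on $[t_0,0)$, and $u_n(t_0)\to u_\circ(t_0)$ in $H^1$. The proof of Theorem \ref{T:main}(1) applies unchanged and shows that $u_n$ has singular set $K$.

By continuous dependence in $H^1$, for large $n$ the solution $u_n$ extends backward to the initial time of $u_\circ$, and its value there converges to $u_0$ in $H^1$.
\end{proof}

\end{document}
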